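\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title[Variation of the N\'eron--Tate height of subvarieties]{Mahler measures of theta functions and the variation of the N\'eron--Tate height of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the N\'eron--Tate height of a subvariety moving in a one-parameter family of abelian varieties over a number field is a Weil height on the base, up to a bounded function. This extends the theorems of Tate and Green from points to subvarieties of any dimension. Over a base of higher dimension we also determine the height up to a bounded function, in terms of a single homogeneous Lipschitz function. The proof expresses the height by Mahler measures of theta functions and compares these over different valued fields.
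\end{abstract}
\maketitle

\section{Introduction}
In 1983 Tate \cite{Tat83} proved that the canonical height of a section of an elliptic surface, taken fiber by fiber, differs from a Weil height on the base curve by a bounded function. In this article we prove the same for subvarieties of any dimension in families of abelian varieties.

Let $S$ be a geometrically integral variety over a number field $K$, let $A\to S$ be an abelian scheme, and let $L$ be a symmetric and relatively ample line bundle on $A$. Let $Z\subseteq A$ be a closed subscheme, flat over $S$, with fibers of pure dimension $d$. Following Philippon \cite{Phi91} and Zhang \cite{Zha95}, the N\'eron--Tate height of the fiber over $t\in S(\overline K)$ is
$$\hat h(Z_t)=\frac{\hat L_t^{d+1}\cdot Z_t}{(d+1)\deg_{L}Z_t}.$$
Here $\hat L_t$ carries the canonical adelic metric, and the arithmetic intersection number is divided by the degree of the number field. If $S$ is a curve, the same formula over $\overline K(S)$ defines the geometric height $\hat h(Z_\eta)$ of the generic fiber.

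\begin{Thm}\label{thm_curve}
Let $S$ be a smooth curve with smooth compactification $\overline S$. There is a $\Q$-divisor $D$ on $\overline S_{\overline K}$ of degree $\hat h(Z_\eta)$ such that
$$\hat h(Z_t)=h_D(t)+O(1)\qquad\text{for all }t\in S(\overline K).$$
\end{Thm}

For $d=0$ this is Green's extension \cite{Gre89} of Tate's theorem, see also Call \cite{Cal89}. That case has been refined by Biesel, Holmes and de Jong \cite{BHdJ17}, by DeMarco and Mavraki \cite{DM20} and by Carney \cite{Car21}. For subvarieties of arbitrary dimension, the best statement we know in the literature is the analogue of Silverman's limit formula \cite{Sil83},
$$\hat h(Z_t)=\hat h(Z_\eta)h(t)+o(h(t)),$$
where $h\ge0$ is a Weil height of degree one on $\overline S$. It holds for all polarized dynamical systems, see Gauthier--Vigny \cite{GV} and the theory of Yuan--Zhang \cite{YZ21}. Theorem \ref{thm_curve} gives the same error terms as for points.

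\begin{Cor}\label{cor_error}
In the situation of Theorem \ref{thm_curve} we have
$$\hat h(Z_t)=\hat h(Z_\eta)h(t)+O\big(1+h(t)^{1/2}\big).$$
The error term is bounded if $\overline S$ has genus $0$ or if $\hat h(Z_\eta)=0$.
\end{Cor}

For $\dim S\ge2$ the statement has to be modified. Already for sections of elliptic schemes, the local heights involve functions like $xy/(x+y)$ of the local Weil heights $x,y$ of two boundary divisors. This is the height jump, see \cite{BHdJ17, BKK16} and, for the universal theta divisor, \cite{BBHdJ26}. We show that such functions account for the height of any family of subvarieties.

For a place $v$ of a number field $K'$ we put $n_v=[K'_v:\Q_v]/[K':\Q]$, and $|\cdot|_v$ extends the usual absolute value of $\Q_v$. Given units $u_1,\dots,u_r$ on a variety $U$, we write $\Log_v=(\log|u_1|_v,\dots,\log|u_r|_v)$. We denote by $\Trop(U)\subseteq\R^r$ the tropical fan of the closure of the image of $U$ in $\mathbb G_m^r$, in the max convention.

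\begin{Thm}\label{thm_base}
Let $S$ be of any dimension. After a finite extension of $K$, there are a geometrically integral variety $U$, a dominant quasi-finite morphism $U\to S$, units $u_1,\dots,u_r$ on $U$, and a Lipschitz function $\Phi\colon\R^r\to\R$, positively homogeneous of degree one, such that
$$\hat h(Z_t)=\sum_{v}n_v\Phi(\Log_v(t))+O(1)$$
for all finite extensions $K'/K$ and all $t\in U(K')$. The sum runs over the places of $K'$, and the bound is independent of $K'$. Moreover, there are finitely many rational functions over $\Q$ such that $\Phi$ agrees with one of them at each rational point of $\Trop(U)$.
\end{Thm}

The constants in both theorems depend on the family, and we do not make them explicit.

The proof has two parts. In projective space, the height of a cycle is a Mahler measure of its Chow form \cite{Phi91, BGS94}. We replace the hyperplanes by the translates of a fixed divisor and obtain a Chow form which is a theta function on $A_t^{d+1}$. This reduces the problem to integrals $\int\log\|s\|\,d\mu$ of theta functions against the Haar measure.

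For the Riemann theta function these integrals were studied by Autissier \cite{Aut06} and by de Jong and Shokrieh \cite{dJS22}. Wilms \cite{Wil21} found their asymptotics over a punctured complex disc by isolating the dominant terms of the theta series in real coordinates. We use this technique at the archimedean places. However, we need arbitrary theta functions, and estimates which are uniform in the place. Our main step, Proposition \ref{pro_compare}, says that the integral is a Lipschitz function of the logarithmic absolute values of finitely many algebraic functions on the base. This holds even if the two fibers being compared lie over different valued fields.

The theorem applies in particular to Arakelov invariants of curves. For a curve $X$ of genus $g\ge2$ over a number field, let $\hat\omega_X^2$ be the self-intersection number of the admissible dualizing sheaf. Let $\varphi(X)$ be the weighted sum of Zhang's local $\varphi$-invariants and $\langle\Delta,\Delta\rangle_X$ the height of the canonical Gross--Schoen cycle \cite{Zha10}. We divide all three by the degree of the field.

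\begin{Cor}\label{cor_curves}
Let $X\to S$ be a smooth projective family of curves of genus $g\ge2$ over a smooth curve. Each of $\hat\omega_{X_t}^2$, $\varphi(X_t)$ and $\langle\Delta,\Delta\rangle_{X_t}$ is of the form $h_D(t)+O(1)$ for a $\Q$-divisor $D$ on $\overline S_{\overline K}$.
\end{Cor}

The archimedean contribution to $\varphi(X_t)$ was already determined in \cite{Wil21}.

\subsubsection*{Outline}
Section \ref{sec_tori} contains two elementary lemmas on real tori. In Section \ref{sec_theta} we approximate theta functions by tropical ones, uniformly in the abelian variety. We compare two fibers of a family in Section \ref{sec_compare} and deduce the behavior of Mahler measures in families in Section \ref{sec_families}. The Chow form is constructed in Section \ref{sec_chow}. In Section \ref{sec_proofs} we prove the theorems and the corollaries.

\section{Polarized real tori}\label{sec_tori}
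This section collects what we need from reduction theory. A \emph{polarized real torus} is a quotient $\Sigma=V/\Lambda$ of a Euclidean space $(V,[\cdot,\cdot])$ by a lattice. We assume $\dim V\le g$, and we integrate over $\Sigma$ with the Haar probability measure. We write $|x|$ for the norm and put
$$\|x\|_\Sigma=\min_{\lambda\in\Lambda}|x+\lambda|,\qquad \Vor=\{x\in V: |x|=\|x\|_\Sigma\}.$$
Thus $x\in\Vor$ if and only if $2|[x,\lambda]|\le|\lambda|^2$ for all $\lambda\in\Lambda$.

By Hermite, $\Lambda$ has a \emph{reduced basis} $(e_i)$. This means that for $x=\sum x_ie_i$ we have
$$|x|^2=\sum_i d_i\xi_i^2,\qquad \xi_i=x_i+\sum_{j>i}n_{ij}x_j,\qquad |n_{ij}|\le\tfrac12,\qquad d_i\le\tfrac43d_{i+1}.$$
The norms $|x|_e=\max|x_i|$ and $\max|\xi_i|$ are equivalent, with constants depending only on $g$. With $\rho_0=g(4/3)^g$ we have $\sum_{j\le i}d_j\le\rho_0d_i$.

\begin{Lem}\label{lem_reduced}
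For all $x\in V$ and all $i$ we have $|x|^2-\|x\|_\Sigma^2\ge d_i(\xi_i^2-\rho_0)$. Further, there is a $\rho\ge1$ depending only on $g$ such that
$$\{|x|_e\le1/\rho\}\subseteq\Vor\subseteq\{|x|_e\le\rho\}.$$
\end{Lem}
\begin{proof}
Subtracting integer multiples of $e_i,e_{i-1},\dots,e_1$ in turn, we achieve $|\xi_j|\le\frac12$ for $j\le i$ without changing $\xi_j$ for $j>i$. Hence $\|x\|_\Sigma^2\le|x|^2-d_i\xi_i^2+\rho_0d_i$. This gives the inequality and the second inclusion.

Now assume $|\xi_j|\le\eta\le\frac12$ for all $j$. If $i$ is the index of the last non-zero coordinate of $\lambda\in\Lambda\setminus\{0\}$, then $|x+\lambda|^2-|x|^2\ge d_i((1-\eta)^2-\rho_0\eta^2)$. This is positive for small $\eta$, which gives the first inclusion.
\end{proof}

A \emph{tropical theta function of level $k$} is a function on $\Sigma$ of the form
$$\psi(x)=\max_{w\in\Sigma[2k]}\left(a_w-\tfrac k2\|x-w\|_\Sigma^2\right)$$
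with $a_w\in\R\cup\{-\infty\}$, not all infinite. We call it \emph{pure} if only one $a_w$ is finite. For every $p\in\Sigma$ the function $y\mapsto\psi(p+y)+\frac k2|y|^2$ is convex on $V$, since it is a supremum of affine functions.

\begin{Lem}\label{lem_short}
Let $\psi$ be a tropical theta function of level $k$ and let $x\in\Sigma$. For $\nu\in\Lambda$, $\alpha\in\R$ and $y\in\Sigma[N]$ we have
$$|\psi(x+\alpha\nu)-\psi(x)|\le\tfrac k2|\nu|^2,\qquad |\psi(x+y)-\psi(x)|\le\tfrac k2N^2\|y\|_\Sigma^2 .$$
\end{Lem}
\begin{proof}
We may assume $|\alpha|\le\frac12$. For $z\in\Vor$ we get $|z+\alpha\nu|^2\le|z|^2+|\nu|^2$. So translation by $\pm\alpha\nu$ increases $\|\cdot\|_\Sigma^2$ by at most $|\nu|^2$, and the first inequality follows. For the second, let $\nu$ be $N$ times a shortest lift of $y$.
\end{proof}

\section{Tropicalization of theta functions}\label{sec_theta}
We now approximate a theta function by a tropical one, with an error which does not depend on the abelian variety. By a \emph{valued field} $F$ we mean either $\C$ with its usual absolute value, or the completed algebraic closure of a complete discretely valued field of characteristic $0$. We fix $g,k\ge1$. We put $c_F=1$ for $F=\C$ and $c_F=-\log|k|$ otherwise. In this section and the next, implied constants depend only on $g$ and $k$.

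Let $B$ be an abelian variety of dimension $g$ over $F$. Every symmetric rigidified line bundle on $B$ has a canonical metric. For such a bundle $\mathcal H$ which is ample, the probability measure $\mu=c_1(\hat{\mathcal H})^g/\mathcal H^g$ on $B^{\mathrm{an}}$ is independent of $\mathcal H$. It is the Haar measure of $B(\C)$ or of the canonical skeleton \cite{Gub10}. The \emph{Mahler measure} of a non-zero section $s$ of a symmetric rigidified line bundle is
$$m(s)=\int_{B^{\mathrm{an}}}\log\|s\|\,d\mu .$$

Let $M$ be symmetric and rigidified and define a principal polarization. A subgroup $H\subseteq B[k]$ is \emph{isotropic} if the commutator pairing of $M^k$ is trivial on it. Its action by translations then lifts to $M^k$, see \cite[\S23]{Mum70}. Every $s\in H^0(B,M^k)$ is a sum of eigenvectors $s_\chi$ for distinct characters of $H$. We call the non-zero ones the \emph{$H$-components} of $s$. They do not depend on the lift. A lifted translation multiplies the canonical metric by a constant and has finite order, so it is an isometry. Writing $s_\chi$ as an average over $H$, we obtain
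\begin{equation}\label{equ_average}
\log\|s_\chi(z)\|\le\max_{h\in H}\log\|s(z+h)\|+O(c_F).
\end{equation}

\begin{Pro}\label{pro_trop}
There is an integer $N_0=N_0(g,k)$ with the following property. For every $(B,M)$ as above there are a polarized real torus $\Sigma$ of dimension at most $g$, a homomorphism $\trop\colon B(F)\to\Sigma$, and for every non-zero $s\in H^0(B,M^j)$ with $j\in\{1,k\}$ a tropical theta function $\psi_s$ of level $j$, such that:
\begin{enumerate}
\item[(i)] The image of $\trop$ is dense, and $\trop(B[N])=\Sigma[N]$ for all $N$.
\item[(ii)] We have $m(s)=\int_\Sigma\psi_s+O(c_F)$.
\item[(iii)] We have $\log\|s(z)\|\le\psi_s(\trop z)+O(c_F)$ for all $z\in B(F)$.
\item[(iv)] For any $z_1,z_2\in B(F)$ there is a $y\in B[N_0]\cap\ker(\trop)$ with
$$\log\|s(z_i+y)\|\ge\psi_s(\trop z_i)-O(c_F)\qquad(i=1,2).$$
\item[(v)] If $j=1$, then $\psi_s$ is pure. There is an isotropic $H\subseteq B[k]\cap\ker(\trop)$ such that, for $j=k$, the functions $\psi_{s_\chi}$ of the $H$-components of $s$ are pure and $\psi_s=\max_\chi\psi_{s_\chi}$.
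\end{enumerate}
\end{Pro}
\begin{proof}
We take for $N_0$ the product of two distinct primes, both large in terms of $g$ and $k$. In both cases below we will have
\begin{equation}\label{equ_psi}
\psi_s(x)=\max_{\lambda\in\Lambda}\left(a_\lambda-\tfrac j2|x-\kappa+\lambda/j|^2\right),
\end{equation}
where $\kappa\in\frac12\Lambda$ and $a_\lambda$ depends only on $\lambda$ modulo $j\Lambda$.

\emph{The archimedean case.} By Siegel reduction we can write $B=\C^g/(\Z^g+\tau\Z^g)$, such that the standard basis of $\Lambda=\Z^g$ is reduced for $|x|^2=2\pi\,{}^tx(\operatorname{Im}\tau)x$ and $d_1\ge\pi\sqrt3$. All $d_i$ are then bounded below in terms of $g$. For $a,b\in\R^g$ we set $\trop(a+\tau b)=b$. There is a point $z_0\in B[2]$ such that every section of $M^j$ has norm
$$\|s(z_0+a+\tau b)\|=\Big|\sum_{\lambda\in\Z^g}\gamma_\lambda\exp\big(\pi ij\,{}^t(b+\lambda/j)\tau(b+\lambda/j)+2\pi i\,{}^t\lambda a\big)\Big|,$$
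where $\gamma_\lambda$ depends only on $\lambda$ modulo $j$. We define $\psi_s$ by \eqref{equ_psi}, with $a_\lambda=\log|\gamma_\lambda|$ and $\kappa$ a lift of $\trop z_0$. Then (i) is clear. So is (v) with $H=\frac1k\Z^g/\Z^g$, since the $H$-components are the partial sums over the classes modulo $k$.

Fix $b\in[0,1)^g$ and divide the series by $\exp\psi_s(\kappa+b)$. We get a Fourier series $f(a)=\sum f_\lambda\exp(2\pi i\,{}^t\lambda a)$ with $\max|f_\lambda|=1$. By Lemma \ref{lem_reduced},
$$|f_\lambda|\le\exp\left(-\tfrac j2\big(|b+\lambda/j|^2-\|b+\lambda/j\|_\Sigma^2\big)\right)\le C\exp(-|\lambda|_e^2/C)$$
with $C=C(g,k)$. The series with $\max|f_\lambda|=1$ and this last bound form a compact set $\mathcal F$ of non-zero entire functions. It is invariant under real translations. Its members are uniformly bounded on $\R^g$, which gives (iii).

The products $f_1f_2$ with $f_1,f_2\in\mathcal F$ also form a compact set of non-zero entire functions. So they are equicontinuous on $\R^g$, and their suprema on $\R^g$ are bounded away from $0$. For large $N_0$ the same holds for their maxima on $\frac1{N_0}\Z^g$. As both factors are bounded above, (iv) follows.

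For (ii) consider the Ronkin function $R_f(y)=\int_{[0,1]^g}\log|f(a+iy)|\,da$, which is convex. By the compactness theorem for subharmonic functions, the functions $\log|f|$ with $f\in\mathcal F$ are bounded in $L^1_{\mathrm{loc}}(\C^g)$. Averaging $R_f(0)\ge2R_f(y)-R_f(2y)$ over a ball gives a uniform lower bound for $R_f(0)$. Hence $R_f(0)=O(1)$, and (ii) follows by integration over $b$.

\emph{The non-archimedean case.} We recall the Raynaud uniformization and the Fourier expansion of theta functions from \cite{BL91, FRSS18}, and the description of the canonical metric from \cite{Gub10}.

We have $B^{\mathrm{an}}=E^{\mathrm{an}}/Y$, where $q\colon E\to B'$ is an extension of an abelian variety with good reduction by a torus $T$. There is a map $\trop\colon E^{\mathrm{an}}\to V$ to the real cocharacter space of $T$. It is a homomorphism with dense image on $E(F)$, and it maps $Y$ isomorphically onto a lattice $\Lambda$. Its kernel $E^0$ is the generic fiber of a formal semi-abelian scheme. The pullback of $M$ to $E^{\mathrm{an}}$ is $q^*M'$, where $M'$ defines a principal polarization on $B'$. The polarization gives an inner product on $V$, which identifies $\Lambda$ with the character group of $T$. The canonical metric is the model metric of $M'$ multiplied by $\exp(-\frac12|x|^2+[\kappa,x])$, where $x=\trop z$ and $\kappa\in V$ is fixed.

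A section of $M^j$ has an expansion $s=\sum_{\lambda\in\Lambda}s_\lambda$ into eigenvectors of $T$. The model norm of $s_\lambda(z)$ is $\|\sigma_\lambda(q(z))\|\exp(-[\lambda,x])$, where $\sigma_\lambda$ is a section of a line bundle on $B'$ algebraically equivalent to $M'^j$. So the supremum of $\log\|s_\lambda\|$ on $\trop^{-1}(x)$, for the canonical metric, has the form $a_\lambda-\frac j2|x-\kappa+\lambda/j|^2$. The action of $Y$ is isometric and permutes the terms in each class modulo $j\Lambda$ transitively. Hence $a_\lambda$ depends only on this class. We define $\psi_s$ by \eqref{equ_psi}. It is the restriction of $\log\|s\|$ to the canonical skeleton $\Sigma$. Thus (ii) and (iii) hold without error term. Property (i) holds because $E(F)$ is divisible.

We prove (iv) without error term. Let $\ell>(2k)^gg!$ be a prime factor of $N_0$ different from the residue characteristic. Lift $z_i$ to $E(F)$, and let $I_i$ be the finite set of $\lambda$ attaining the maximum in \eqref{equ_psi} at $\trop z_i$. Restrict the translate of $s$ by $z_i$ to $E^0$ and scale it to have supremum norm $1$. Its reduction $\tilde s_i$ to the special fiber $\tilde E$ is a sum of non-zero eigenvectors with the characters $\lambda\in I_i$. Since $\tilde E[\ell]$ lifts to $E^0$, it is enough to find a point of $\tilde E[\ell]$ at which $\tilde s_1\tilde s_2$ does not vanish.

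Choose one eigenvector from each of the two sums. Their zeros define an effective divisor $W$ on $\tilde B'$, numerically equivalent to $2j$ times the principal polarization. We claim that $W$ does not contain $\tilde B'[\ell]$. We may assume $g'=\dim B'>0$. If the claim fails, the intersection of all translates of $W$ by $\tilde B'[\ell]$ is non-empty. By B\'ezout's inequality, the degrees of its components with respect to $W$ sum to at most $W^{g'}=(2j)^{g'}g'!<\ell$. The $\ell$-group $\tilde B'[\ell]$ permutes these components, so it stabilizes each component $W_1$. Then $[\ell]$ has degree at least $\ell^{2g'}$ on $W_1$, and the projection formula gives $\ell^{2\dim W_1}\deg W_1\ge\ell^{2g'}$. Hence $\deg W_1\ge\ell^2$, a contradiction.

Choose a point of $\tilde E[\ell]$ which does not lie over $W$. On its orbit under $\tilde T$, the product $\tilde s_1\tilde s_2$ is a non-zero Laurent polynomial with exponents in $I_1+I_2$. For $\lambda\in I_i$ the vector $\trop z_i-\kappa+\lambda/j$ lies in $\Vor$. So differences of exponents lie in $4j\Vor$. Since $\ell>2j$, this set contains no non-zero vector of $\ell\Lambda$. The exponents therefore give distinct characters of $\tilde T[\ell]$, and the polynomial does not vanish identically on $\tilde T[\ell]$. This proves (iv).

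For $j=1$ we have $\psi_s(x)=a_0-\frac12\|x-\kappa\|_\Sigma^2$, and $\|s\|$ is even because $M$ is symmetric. By (iii) and (iv) the function $\psi_s$ is even, so $2\kappa\in\Lambda$. Finally, the action of $T[k]$ on $q^*M'^k$ commutes with that of $Y$ and descends to $M^k$. The components for $H=T[k]$ are the partial sums over the classes modulo $k\Lambda$. This gives (v).
\end{proof}

\section{Comparison of two fibers}\label{sec_compare}
In this section we show that the values of finitely many theta functions at torsion points control the Mahler measure. We fix a multiple $N\ge\rho$ of $2kN_0$, depending only on $g$ and $k$.

Let $U$ be a geometrically integral variety over $K$ and $B\to U$ an abelian scheme of relative dimension $g$. Let $M$ be a symmetric rigidified line bundle defining a principal polarization. Let $\theta$ and $s$ be non-zero sections of $M$ and $M^k$. After enlarging $K$ and replacing $U$ by a dense open subset of a finite cover, we can arrange the following.
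\begin{enumerate}
\item[(a)] The group scheme $B[N]$ is a constant group $G$, and the action of every isotropic subgroup $H\subseteq G[k]$ lifts to $M^k$.
\item[(b)] Let $\mathcal S$ be the finite set consisting of $\theta$, $s$, and the $H$-components of $s$ for all isotropic $H$. No element of $\mathcal S$ vanishes identically on a fiber.
\item[(c)] For $\sigma\in\mathcal S$ and $x\in G$, the section $x^*\sigma$ is zero or vanishes nowhere.
\end{enumerate}
We then call the family \emph{prepared}. The isomorphism $[N]^*M\cong M^{N^2}$ trivializes $x^*M^{N^2}$, isometrically over every valued field. Hence the non-zero sections $(x^*\sigma)^{N^2}$ are units $u_1,\dots,u_r$ on $U$. For a valued field $F\supseteq K$ and $P\in U(F)$ we put $\Log(P)=(\log|u_i(P)|)_i$. Its coordinates are the finite ones among the numbers $N^2\log\|\sigma_P(x)\|$.

\begin{Pro}\label{pro_compare}
Consider a prepared family, two valued fields $F,F'$ containing $K$, and points $P\in U(F)$ and $P'\in U(F')$. Then
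$$m(s_P)-m(s_{P'})=O(\epsilon),\qquad\text{where }\ \epsilon=|\Log(P)-\Log(P')|_\infty+c_F+c_{F'}.$$
\end{Pro}
\begin{proof}
We apply Proposition \ref{pro_trop} to both fibers and mark the objects belonging to $P'$ with a prime. Let $G_0$ be the kernel of $\trop\colon G\to\Sigma[N]$. By (ii) and by symmetry, it is enough to prove
\begin{equation}\label{equ_goal}
\int_{\Sigma'}\psi'_s\ge\int_\Sigma\psi_s-O(\epsilon).
\end{equation}

\emph{Step 1: the group $G_0$ is small in $\Sigma'$.} Write $\psi_\theta=a-\frac12\|\cdot-\kappa\|_\Sigma^2$, and similarly for $P'$. By (i), (iii) and (iv) we have $a=\max_{x\in G}\log\|\theta_P(x)\|+O(c_F)$. So $a=a'+O(\epsilon)$.

Choose $x_0\in G$ with $\trop x_0=\kappa$, and let $y\in G_0$. Applying (iv) to $x_0$ and $x_0+y$, we find two elements of $G$ with difference $y$ at which $\log\|\theta_P\|\ge a-O(\epsilon)$. At these elements $\log\|\theta_{P'}\|\ge a'-O(\epsilon)$. By (iii), their images in $\Sigma'$ have squared distance $O(\epsilon)$ from $\kappa'$. Therefore
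\begin{equation}\label{equ_small}
\|\trop'y\|_{\Sigma'}^2=O(\epsilon)\qquad(y\in G_0).
\end{equation}
By Lemma \ref{lem_short}, translation by an element of $\trop'(G_0)$ changes each $\psi'_\sigma$ by $O(\epsilon)$.

\emph{Step 2: values at torsion points.} Let $\sigma\in\mathcal S$ and $x\in G$. By (iv), (iii) and Step 1, there is a $y\in G_0$ with
$$\psi_\sigma(\trop x)\le\log\|\sigma_{P'}(x+y)\|+O(\epsilon)\le\psi'_\sigma(\trop'x)+O(\epsilon).$$
Exchanging $P$ and $P'$, we conclude
\begin{equation}\label{equ_values}
\psi_\sigma(\trop x)=\psi'_\sigma(\trop'x)+O(\epsilon).
\end{equation}
For $\sigma=\theta$ and $x=x_0$, this shows that the $N$-torsion point $\trop'x_0-\kappa'$ has squared norm $O(\epsilon)$. Applying \eqref{equ_values} to $\theta$ at $x_0+x$ and using Lemma \ref{lem_short}, we get
\begin{equation}\label{equ_distance}
\|\trop x\|_\Sigma^2=\|\trop'x\|_{\Sigma'}^2+O(\epsilon)\qquad(x\in G).
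\end{equation}

\emph{Step 3: a homomorphism $\Sigma\to\Sigma'$.} Let $(e_i)$ be a reduced basis of $\Lambda$. Choose $x_i\in G$ with $\trop x_i=e_i/N$, and let $y_i\in V'$ be a shortest lift of $\trop'x_i$. We define a linear map $\iota\colon V\to V'$ by $\iota(e_i)=Ny_i\in\Lambda'$. It induces a homomorphism $\iota\colon\Sigma\to\Sigma'$. Since $G$ is generated by $G_0$ and the $x_i$, we have
\begin{equation}\label{equ_iota}
\trop'x-\iota(\trop x)\in\trop'(G_0)\qquad(x\in G).
\end{equation}
By Lemma \ref{lem_reduced}, the vectors $e_i/N$ and $(e_i\pm e_j)/N$ with $i\ne j$ lie in $\Vor$. So \eqref{equ_distance} gives
$$|\iota e_i|^2=|e_i|^2+O(\epsilon),\qquad|\iota e_i\pm\iota e_j|^2\ge|e_i\pm e_j|^2-O(\epsilon).$$
The two signs together imply $[\iota e_i,\iota e_j]=[e_i,e_j]+O(\epsilon)$. As $|\cdot|_e\le\rho$ on $\Vor$, we obtain
\begin{equation}\label{equ_gram}
|\iota y|^2=|y|^2+O(\epsilon)\qquad(y\in\Vor).
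\end{equation}

\emph{Step 4: transfer of the integral.} For each point of $\trop'(G_0)$ take $N$ times a shortest lift. By \eqref{equ_small}, these are vectors of $\Lambda'$ of squared length $O(\epsilon)$. Together with the $\iota e_i$ they generate $\Lambda'/N\Lambda'$, because $\trop'(G)=\Sigma'[N]$. Hence $V'$ is spanned by $\iota(V)$ and at most $g$ of them, say $\nu_1,\dots,\nu_n$. The homomorphism
$$\Sigma\times(\R/\Z)^n\to\Sigma',\qquad(x,\alpha)\mapsto\iota x+\sum\alpha_i\nu_i$$
is surjective, so it preserves the Haar probability measures. By Lemma \ref{lem_short},
\begin{equation}\label{equ_transfer}
\int_{\Sigma'}\psi'_s=\int_\Sigma\psi'_s\circ\iota+O(\epsilon).
\end{equation}

\emph{Step 5: a pointwise bound.} Let $H\subseteq G_0$ be the subgroup given by (v) at $P$. Let $\sigma\in\mathcal S$ be an $H$-component of $s$, and write $\psi_\sigma=a_\sigma-\frac k2\|\cdot-w\|_\Sigma^2$ with $w\in\Sigma[2k]$. The function
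$$\Gamma(y)=\psi'_\sigma(\iota w+\iota y)+\tfrac k2|\iota y|^2$$
is convex on $V$. By \eqref{equ_values}, \eqref{equ_iota}, \eqref{equ_gram} and Step 1, it equals $a_\sigma+O(\epsilon)$ at $0$ and at all $\pm e_i/N$. So a subgradient of $\Gamma$ at $0$ takes values $O(\epsilon)$ on the $e_i$. It follows that $\Gamma\ge a_\sigma-O(\epsilon)$ on $\Vor$. By \eqref{equ_gram}, this means $\psi'_\sigma\circ\iota\ge\psi_\sigma-O(\epsilon)$ on all of $\Sigma$.

Now we apply (iv), \eqref{equ_average} and (iii) at $P'$. On the dense image of $\trop'$, and hence everywhere, they give
$$\psi'_\sigma\le\max_{h\in H}\psi'_s(\cdot+\trop'h)+O(\epsilon)\le\psi'_s+O(\epsilon).$$
The last inequality holds because $H\subseteq G_0$. Thus $\psi'_s\circ\iota\ge\psi_\sigma-O(\epsilon)$. Taking the maximum over the $H$-components, we get $\psi'_s\circ\iota\ge\psi_s-O(\epsilon)$. Together with \eqref{equ_transfer}, this proves \eqref{equ_goal}.
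\end{proof}

\section{Mahler measures in families}\label{sec_families}
Next we compare each fiber over a local field with a fiber over a field of power series. For a place $v$ of $K$, let $\C_v$ be the completed algebraic closure of $K_v$. Let $F_0$ be the completed field of Puiseux series over $\overline K$ in a variable $\varpi$, with $\log|\varpi|=-1$. Note that $c_{F_0}=0$. We write $O_v(1)$ for a quantity bounded by a constant which depends only on the family and on $v$, and which is zero for almost all $v$.

We use two facts from tropical geometry \cite[Chapters 2 and 3]{MS15}. Let $X\subseteq\mathbb G_m^r$ be the closure of the image of $U$. First, the image of $X(F_0)$ under $\Log$ is $\Trop(U)\cap\Q^r$, and every non-empty fiber of this map is Zariski dense in $X$. In particular, $\Log(U(F_0))=\Trop(U)\cap\Q^r$. Secondly, $X$ has a finite tropical basis. That is, there are finitely many Laurent polynomials vanishing on $X$, such that $\xi\in\Trop(U)$ if and only if, for each of them, the maximum of $\langle\alpha,\xi\rangle$ over its exponents $\alpha$ is attained at least twice. We enlarge $K$ to contain their coefficients.

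\begin{Pro}\label{pro_family}
For every prepared family there is a Lipschitz function $\Phi_s\colon\R^r\to\R$, positively homogeneous of degree one, such that
\begin{align*}
m(s_P)&=\Phi_s(\Log P)&&\text{for }P\in U(F_0),\\
m(s_P)&=\Phi_s(\Log P)+O_v(1)&&\text{for }P\in U(\C_v).
\end{align*}
There are finitely many rational functions over $\Q$ such that $\Phi_s$ agrees with one of them at each point of $\Trop(U)\cap\Q^r$.
\end{Pro}
\begin{proof}
By Proposition \ref{pro_compare}, the first equation defines a function on $\Trop(U)\cap\Q^r$, which is Lipschitz with some constant $C$. For $\beta\in\Q_{>0}$, the automorphism $\varpi\mapsto\varpi^\beta$ of $F_0$ multiplies both $m(s_P)$ and $\Log P$ by $\beta$. So the function is homogeneous under $\Q_{>0}$. The formula $\Phi_s(\xi)=\inf_{\xi'}(\Phi_s(\xi')+C|\xi-\xi'|_\infty)$ extends it to a positively homogeneous Lipschitz function on $\R^r$.

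Let $P\in U(\C_v)$ and $\xi=\Log P$. Each polynomial of the tropical basis vanishes at $P$. By the triangle inequality, it has two exponents $\alpha$ for which $\langle\alpha,\xi\rangle$ is maximal up to $O_v(1)$. Thus $\xi$ satisfies, up to $O_v(1)$, one of finitely many systems of homogeneous linear inequalities, each of which defines a rational cone in $\Trop(U)$. By Hoffman's error bound for linear inequalities \cite{Hof52}, the distance from $\xi$ to $\Trop(U)\cap\Q^r$ is $O_v(1)$. We apply Proposition \ref{pro_compare} to $P$ and to points $P'\in U(F_0)$ approaching this distance. This gives the second equation.

For the last assertion let $P\in U(F_0)$. By (iii) and (iv) of Proposition \ref{pro_trop}, each value of $\psi_\sigma$ on $\Sigma[N]$, for $\sigma\in\mathcal S$, is a coordinate of $N^{-2}\Log P$. The values of $\psi_\theta$ determine the Gram matrix of a reduced basis, as in Step 3 above. So its entries, and the maxima $a_\chi$ of the pure functions $\psi_{s_\chi}$ in (v), are values at $\Log P$ of rational linear forms from a fixed finite set. In the coordinates of the reduced basis we have
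$$m(s_P)=\int_{[0,1]^{\dim\Sigma}}\max_{\chi,w}\left(a_\chi-\tfrac k2|x-w|^2\right)dx.$$
Here $w\in\frac1{2k}\Lambda$ runs over the lifts of the center of $\psi_{s_\chi}$ with $|w|_e\le\rho+1$, and there are only finitely many possible sets of such $w$. The integrand is a quadratic form plus a maximum of affine functions. We triangulate the domains of linearity of this maximum without new vertices. By Cramer's rule, the vertices are given by rational functions of $\Log P$ from a finite set. Hence the same holds for the integral.
\end{proof}

\section{Heights of subvarieties as Mahler measures}\label{sec_chow}
This section reduces the height of an arbitrary cycle to heights of divisors. The ground field is a number field, or the function field of a curve over $\overline\Q$. In the second case we put $n_v=1$ and $\log|\cdot|_v=-\ord_v$. We use intersection numbers and Deligne pairings of integrable adelic line bundles as in \cite{Zha95, YZ21}, and we write these bundles additively.

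Let $E$ be a divisor on an abelian variety $B$ of dimension $n$, and let $\mathcal H$ be symmetric and ample. We put
$$\mathbf m(E)=\frac{\hat{\mathcal H}^n\cdot E}{\mathcal H^n}.$$
Assume that $E=\operatorname{div}(s)$ for a section $s$ of a symmetric rigidified bundle $\mathcal M$. Pulling back by $[2]$ shows that $\hat{\mathcal H}^n\cdot\hat{\mathcal M}=0$. So the induction formula of Chambert-Loir and Thuillier \cite{CT09} reads
\begin{equation}\label{equ_mahler}
\mathbf m(E)=\sum_vn_v\,m_v(s),
\end{equation}
where $m_v$ is the Mahler measure at $v$. For any $E$ we have $2\,\mathbf m(E)=\mathbf m(E+[-1]^*E)$. Hence $\mathbf m$ does not depend on $\mathcal H$. It is additive, and by the projection formula it is invariant under pullback by isogenies.

Now let $A$ be an abelian variety of dimension $g\ge1$, let $L$ be symmetric and ample, and let $\Theta$ be a symmetric effective divisor in $|L|$. For an effective cycle $Z$ of dimension $d$ on $A$, let $R(Z)$ be the pushforward of $Z\times\Theta^{d+1}$ under
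$$A\times A^{d+1}\to A^{d+1},\qquad(z,x_0,\dots,x_d)\mapsto(z-x_0,\dots,z-x_d).$$
It is an effective divisor. Its points correspond to tuples of $d+1$ translates of $\Theta$ with a common point on $Z$.

\begin{Pro}\label{pro_chow}
We have
$$\hat h(Z)=\frac{\mathbf m(R(Z))}{(d+1)\deg_LZ}-\mathbf m(\Theta).$$
\end{Pro}
\begin{proof}
Put $e=L^g$ and $n=g(d+1)$. Let $\mathcal H$ be the sum of the pullbacks of $L$ from the factors of $A^{d+1}$, and let $\hat L_i$ be the pullback of $\hat L$ by $z-x_i$. Then
$$\hat{\mathcal H}^n\cdot R(Z)=(\hat L_0+\dots+\hat L_d)^n\cdot(Z\times\Theta^{d+1}).$$
By the projection formula, a monomial containing $\hat L_i^{g+1}$ contributes a multiple of $\hat L^{g+1}\cdot A=0$. Only $\prod\hat L_i^g$ remains, and its multinomial coefficient also occurs in $\mathcal H^n$. Let $\delta(z,x)=z-x$, and let $\overline N$ be the Deligne pairing of $g$ copies of $\delta^*\hat L$ for the projection $A\times\Theta\to A$. Pushing forward along the $d+1$ copies of $\Theta$, we get
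\begin{equation}\label{equ_N}
e^{d+1}\,\mathbf m(R(Z))=\prod_{i=0}^d\hat L_i^g\cdot(Z\times\Theta^{d+1})=\overline N^{d+1}\cdot Z.
\end{equation}

We compute $\overline N$ with rational coefficients. Since $c_1(L)^g$ is a zero-cycle of degree $e$, the underlying bundle $N$ is numerically equivalent to $e\Theta$. It is symmetric because $\Theta$ is. Hence $N=eL$.

Write $\delta^*\hat L=p_1^*\hat L+p_2^*\hat L-\hat{\mathcal P}$. Pullback by $[2]\times\mathrm{id}$ multiplies the three terms by $4$, $1$ and $2$. By multilinearity and base change,
$$\overline N-e\hat L=\sum_{j=0}^{2g}\overline N_j\qquad\text{with}\qquad[2]^*\overline N_j=2^j\overline N_j.$$
Here $\overline N_0$ is the pullback of a bundle of degree $\hat L^g\cdot\Theta=e\,\mathbf m(\Theta)$ on the ground field. The underlying bundles $N_j$ lie in different eigenspaces of $[2]^*$ and have sum zero, so they are trivial.

For $j\ge1$ and any place $v$, the bounded function $f=\log\|1\|_v$ of $\overline N_j$ satisfies $f\circ[2]=2^jf+\mathrm{const}$. Comparing the oscillations of both sides shows that $f$ is constant. So $\overline N_j$ comes from the ground field. Its degree equals $2^j$ times itself and is therefore zero. We conclude that
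$$\overline N^{d+1}\cdot Z=e^{d+1}\left(\hat L^{d+1}\cdot Z+(d+1)\deg_L(Z)\,\mathbf m(\Theta)\right).$$
The proposition now follows from \eqref{equ_N}.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}
It remains to combine the last two sections. We start with a base of arbitrary dimension.

\begin{proof}[Proof of Theorem \ref{thm_base}]
We work over an algebraic closure of $K(S)$. The finitely many objects chosen below are defined over a finite extension. They spread out over a dense open subset $U$ of a finite cover of $S$, compatibly with specialization.

By Proposition \ref{pro_chow}, $\hat h(Z_t)$ is a fixed rational linear combination of two functions $\mathbf m(E_t)$, where $E$ is an effective divisor on an abelian variety $B$. The divisor $E+[-1]^*E$ is a difference of two ample, symmetric and effective divisors. So we may assume that $E$ has these three properties.

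By \cite[\S23]{Mum70} there are an isogeny $\phi\colon B\to B_0$ and a symmetric line bundle $M$ defining a principal polarization on $B_0$, such that $\mathcal O(E)$ is algebraically equivalent to $\phi^*M$. Both bundles are symmetric, so they differ by a $2$-torsion element of $\mathrm{Pic}^0(B)$. Choose an isogeny $\phi'\colon B_0\to B$ with $\phi\phi'=[n]$. Then $(2\phi')^*E$ is the divisor of a section $s$ of $M^{4n^2}$. By \eqref{equ_mahler} we get $\mathbf m(E_t)=\sum_vn_v\,m_v(s_t)$.

We may assume that the finitely many families $(B_0,M,s)$ obtained in this way are prepared over the same $U$. We collect all their units, and we let $\Phi$ be the corresponding rational linear combination of the functions $\Phi_s$ of Proposition \ref{pro_family}. The weighted sum of the errors $O_v(1)$ over the places of $K'$ is bounded independently of $K'$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_curve}]
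We use $U$ and $\Phi$ from the previous proof. We may assume that $U$ is smooth and that the induced map $p\colon\overline U\to\overline S$ of smooth projective curves is a Galois cover. We enlarge $K$ so that the boundary points of $U$ are rational. Put
$$D'=\sum_{Q\in\overline U\setminus U}\Phi(-\ord_Qu_1,\dots,-\ord_Qu_r)\,Q.$$
A local parameter at a point $Q\in\overline U(\overline K)$ embeds $\overline K(U)$ into $F_0$. This gives a point of $U(F_0)$ with $\Log=-\ord_Qu$. Hence $D'$ has rational coefficients. By Section \ref{sec_chow} over $\overline K(U)$ and the first equation of Proposition \ref{pro_family}, we have $\deg D'=\deg(p)\,\hat h(Z_\eta)$.

Choose local Weil heights $\lambda_{Q,v}\ge0$ for the boundary points. They satisfy
$$\Log_v=-\sum_Q\lambda_{Q,v}\ord_Qu+O_v(1),\qquad\min(\lambda_{Q,v},\lambda_{Q',v})=O_v(1)\quad(Q\ne Q').$$
So at each point at most one term of the sum exceeds $O_v(1)$. As $\Phi$ is Lipschitz and homogeneous, we obtain
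$$\Phi\circ\Log_v=\sum_Q\Phi(-\ord_Qu)\lambda_{Q,v}+O_v(1).$$
Summing over $v$ gives $\hat h(Z_{p(t')})=h_{D'}(t')+O(1)$ on $U(\overline K)$. The left hand side is invariant under the Galois group of $p$, and the average of the conjugates of $D'$ is $p^*D$ with $D=p_*D'/\deg p$. Hence $\hat h(Z_t)=h_D(t)+O(1)$ outside a finite subset of $S(\overline K)$. The remaining points only change the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_error}]
Up to a bounded function, $h_D-\hat h(Z_\eta)h$ is the height of a $\Q$-divisor $D_0$ of degree zero. This height is the N\'eron--Tate pairing of $D_0$ with the image of $t$ in the Jacobian $J$ of $\overline S$, again up to a bounded function. The Cauchy--Schwarz inequality gives the general estimate, and $J=0$ in genus $0$.

If $\hat h(Z_\eta)=0$, the pairing is bounded below on the curve, since $\hat h(Z_t)\ge0$. Every point of $J(\overline K)$ is a sum of $\dim J$ points of the curve. So the pairing with $D_0$ is a homomorphism $J(\overline K)\to\R$ which is bounded below, and it vanishes.
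\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_curves}]
After a finite Galois base change, we can choose a symmetric theta bundle on the relative Jacobian and a divisor class $\alpha$ with $(2g-2)\alpha=\omega_{X/S}$. Let $Z_1$ and $Z_2$ be the images of $x\mapsto x-\alpha$ and $(x,y)\mapsto x-y$. Over a dense open subset they are flat and their formation commutes with specialization. By Zhang \cite{Zha10} and de Jong \cite{dJo18} we have
\begin{gather*}
\hat h(Z_{1,t})=\frac{\hat\omega_{X_t}^2}{8(g-1)},\qquad \hat h(Z_{2,t})=\frac{(3g-1)\hat\omega_{X_t}^2-2\varphi(X_t)}{12g(g-1)},\\
\langle\Delta,\Delta\rangle_{X_t}=\frac{2g+1}{2g-2}\,\hat\omega_{X_t}^2-\varphi(X_t).
\end{gather*}
So the three invariants are rational linear combinations of $\hat h(Z_{1,t})$ and $\hat h(Z_{2,t})$. We apply Theorem \ref{thm_curve} and descend to $S$ as at the end of its proof.
\end{proof}

\end{document}
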